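\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Ce}{\mathcal{C}^{\exp}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Int}{Int}

\title{Loci of integrability for real oscillatory integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the locus of integrability of a function in the class $\Ce$ of real subanalytic oscillatory integrals is the zero locus of a function of the same class. This was known for integration in one variable and was open in general. The result holds for all the spaces $L^p$ and $L^p_{\rm loc}$ with $0<p\leq\infty$. We also show that critical exponents of integrability in this class are rational and never attained, and that oscillatory integrals with several frequency variables have a rational optimal decay rate.
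\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\R^m$ be a globally subanalytic set. To subanalytic functions $g$ and $\varphi$ on $X\times\R^n\times\R^k$, with $g$ integrable in the last $k$ variables, one associates the oscillatory integral
\[
f(x,y)=\int_{\R^k} g(x,y,v)\,e^{\ii\varphi(x,y,v)}\,dv .
\]
Such functions belong to the algebra $\Ce(X\times\R^n)$ of Cluckers, Comte, Miller, Rolin and Servi \cite{CCMRS}, whose definition is recalled below. These algebras are stable under integration. For $f\in\Ce(X\times\R^n)$ and $0<p\leq\infty$ we put
\[
\Int^p(f)=\{x\in X\mid f(x,\cdot)\in L^p(\R^n)\}.
\]
The set $\Int^1(f)$ is the \emph{locus of integrability} of $f$. We prove the following.

\begin{theorem}\label{thm:loci}
Let $f\in\Ce(X\times\R^n)$ and $0<p\leq\infty$. Then there is $h\in\Ce(X)$ such that
\[
\Int^p(f)=\{x\in X\mid h(x)=0\}.
\]
The same holds with $L^p_{\rm loc}(\R^n)$ in place of $L^p(\R^n)$.
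\end{theorem}

Conversely, the zero locus of $h$ is the locus of integrability of $(x,y)\mapsto h(x)$. So zero loci and loci of integrability are the same sets.

For functions without oscillation, this correspondence is due to Cluckers and Miller \cite{CM2,CM3}. Over non-archimedean local fields, it was proved for oscillatory functions, for integrability and boundedness, by Cluckers, Gordon and Halupczok \cite{CGH}. Over the reals, the case $n=1$, $p=1$ is in \cite{CCMRS}. The case of general $n$ and $p=1$ is recorded as open in the recent survey \cite[\S3.1]{C26}.

There are two difficulties. First, $|f|$ need not lie in $\Ce$, and the existence of iterated integrals does not imply integrability. Second, $\Ce$ contains functions such as $e^{-|y|}$, the Fourier transform of $1/\pi(1+v^2)$, whose asymptotic expansion at infinity vanishes. Hence the convergent expansions used in \cite{CM3} are not available.

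Our proof also describes the dependence on $p$.

\begin{theorem}\label{thm:classes}
Let $f\in\Ce(X\times\R^n)$. For each $x\in X$ the set
\[
\Lambda(x)=\{p\in(0,\infty)\mid f(x,\cdot)\in L^p(\R^n)\}
\]
is an open interval, possibly empty, with endpoints in $\Q\cup\{\infty\}$. For each $p_0>0$, only finitely many sets $\Lambda(x)\cap[p_0,\infty)$ occur as $x$ runs over $X$.
\end{theorem}

Without oscillation, the sets $\Lambda(x)$ themselves are finite in number \cite{CM3}. An example at the end of the paper shows that this fails in $\Ce$, so $p_0$ is needed.

\begin{cor}\label{cor:fourier}
Let $g\in\Ce(\R^k)$ be integrable, let $P:\R^k\to\R^n$ be subanalytic, and put
\[
E(y)=\int_{\R^k}g(v)\,e^{\ii\langle y,P(v)\rangle}\,dv .
\]
\begin{itemize}
\item[(i)] Either $E$ lies in no $L^p(\R^n)$ with $p<\infty$, or there is a rational $p_0\geq0$ such that, for $0<p<\infty$, one has $E\in L^p(\R^n)$ if and only if $p>p_0$.
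\item[(ii)] Either $E(y)=O(|y|^{-N})$ for all $N$, or there are a rational $a\geq0$, an integer $b\geq0$ and $C>0$ such that
\[
|E(y)|\leq C\,\frac{\log^b(2+|y|)}{(1+|y|)^{a}}\quad\text{on }\R^n,\qquad
\limsup_{|y|\to\infty}|y|^a|E(y)|>0 .
\]
\end{itemize}
\end{cor}

When $g$ is the characteristic function of a cube and $P$ is a system of monomials, $p_0$ is the convergence exponent of the singular integral in Tarry's problem. It has been computed in particular cases; see \cite{ACK} for $k=1$ and \cite{BGZZ} for $k=2$. By (i), for every polynomial map this exponent, if finite, is rational, and the integral diverges at a positive critical exponent. Decay by some unspecified power was obtained for dominant maps over the $p$-adic numbers in \cite[Chapter 6]{C03}, and under a hyperplane condition over the reals in \cite{CM4}. Part (ii) concerns the optimal power.

The method comes from Cluckers's thesis \cite[Chapters 4--6]{C03}. There, functions are prepared in one variable around a center, and sets are rectilinearized. Integrability is read off from the exponents of finitely many terms which cannot cancel, and stability under integration keeps the resulting quantities inside one algebra. Rectilinearization was used for real Lebesgue classes in \cite{CM3}.

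In our setting the terms can cancel, and two further steps are needed. In section \ref{sec:amp} we use preparation to write each function of $\Ce$ as a finite sum of oscillating terms with \emph{smooth} amplitudes. In section \ref{sec:cube} we show that the size of such a sum near a corner of a cube is controlled by its size along each face separately. The condition that we impose there on differences of phases is borrowed from the notion of a good formal structure for irregular connections \cite{Sab}. It follows that membership of $L^p$, for $p<\infty$, is equivalent to a weighted $L^2$ condition. This can be handled inside $\Ce$, because $|f|^2=f\bar f$.

\subsection*{Terminology and notation}
Subanalytic always means globally subanalytic, and $\N$ contains $0$. For a subanalytic set $Z$, let $\cC(Z)$ be the $\R$-algebra generated by the subanalytic functions on $Z$ and the logarithms of the positive ones. Let $\Ce(Z)$ be the $\C$-linear span of the functions $g\,e^{\ii\varphi}\gamma_{h,\ell}$, where $g\in\cC(Z)$, $\varphi$ is subanalytic, and
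\[
\gamma_{h,\ell}(z)=\int_\R h(z,t)(\log|t|)^\ell e^{\ii t}\,dt .
\]
Here $\ell\in\N$, and $h$ is subanalytic with $h(z,\cdot)\in L^1(\R)$ for all $z$. It is clear from the definition that $\Ce$ is stable under complex conjugation, composition with subanalytic maps, and extension by zero.

A \emph{zero locus} in $X$ is a set $\{h=0\}$ with $h\in\Ce(X)$. We write $A\asymp B$ if $A/B$ is bounded above and below by positive constants. We assume $n\geq1$.

\section{Preliminary results}

We recall the results that we use.

\begin{theorem}[Integration]\label{thm:int}
\leavevmode
\begin{itemize}
\item[(a)] \cite{CM1} If $g\in\cC(X\times\R^n)$ and $g(x,\cdot)$ is integrable for all $x$, then $x\mapsto\int g(x,y)\,dy$ lies in $\cC(X)$.
\item[(b)] \cite{CCMRS} $\Ce(X)$ is a $\C$-algebra. For $f\in\Ce(X\times\R^n)$ there is a function in $\Ce(X)$ which equals $\int f(x,y)\,dy$ at each $x\in\Int^1(f)$.
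\item[(c)] \cite{CCMRS} For $f\in\Ce(X\times\R)$, the set $\Int^1(f)$ is a zero locus.
\end{itemize}
\end{theorem}

By (b), a finite intersection of zero loci is a zero locus: take $\sum|h_j|^2$.

\begin{theorem}[Preparation \cite{LR}]\label{thm:prep}
Let $h_1,\ldots,h_k$ be subanalytic functions on $Z\times\R$. Then $Z\times\R$ is a finite disjoint union of graphs of subanalytic functions on subsets of $Z$ and of bands
\[
\{(z,\theta(z)+\epsilon s)\mid z\in Z',\ a(z)<s<b(z)\},
\]
with $Z'\subset Z$ and $\theta,a,b$ subanalytic, $\epsilon=\pm1$ and $0\leq a<b$ (where $b\equiv\infty$ is allowed), such that on each band
\[
h_j=A_j(z)\,s^{r_j}\,U_j\bigl(c(z),(a(z)/s)^{1/q},(s/b(z))^{1/q}\bigr).
\]
Here $q\geq1$ is an integer, $r_j\in\Q$, $A_j$ is subanalytic, and $c$ is a bounded subanalytic map. The function $U_j$ is analytic and nowhere zero on a neighbourhood of the closure of the range of its argument.
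\end{theorem}

A function on $(0,1)^d$ is called \emph{normal} if it equals $z^\alpha U(z)$, with $\alpha\in\Z^d$ and $U$ analytic and nowhere zero on a neighbourhood of $[0,1]^d$. The next statement is the usual form for functions of Hironaka's uniformization and rectilinearization theorems; see \cite{Hir,BM,Par}.

\begin{theorem}[Rectilinearization]\label{thm:rect}
Let $h_1,\ldots,h_k$ be subanalytic functions on a subanalytic set $Z\subset\R^d$. There are finitely many maps $\sigma:(0,1)^d\to Z$, analytic and subanalytic, whose images cover $Z$ up to a set of dimension $<d$, such that $\det D\sigma$ is normal and each $h_j\circ\sigma$ is normal or identically zero.
\end{theorem}

\section{Smooth amplitudes}\label{sec:amp}

Call a function on $Z$ \emph{elementary} if it is a finite sum of terms
\begin{equation}\label{eq:elem}
g(z)\,e^{\ii\varphi(z)}\,G(c(z)),
\end{equation}
where $g\in\cC(Z)$, $\varphi$ is subanalytic, $c$ is a subanalytic map from $Z$ to a compact box, and $G$ is a complex $C^\infty$ function on that box. The elementary functions form an algebra. A function which is elementary on each part of a finite subanalytic partition is elementary.

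\begin{proposition}\label{prop:elem}
Every function in $\Ce(Z)$ is elementary.
\end{proposition}

\begin{proof}
It suffices to treat $\gamma_{h,\ell}$. Apply Theorem \ref{thm:prep} to $h$ and to the function $t$, and consider the contribution of one band. After partitioning its base, we may suppose that the factor $A(z)$ of $h$ is nowhere zero. Expanding $(\log|t|)^\ell$, we write $h\cdot(\log|t|)^\ell$ as a finite sum of terms
\[
g(z)\,s^r(\log s)^l\,V\bigl(c(z),(a/s)^{1/q},(s/b)^{1/q}\bigr),
\]
where $g\in\cC(Z')$, $r$ is the exponent of $h$, and $V$ is analytic near the closure of the range of its argument. Since $h(z,\cdot)$ is integrable, $r<-1$ if $b\equiv\infty$, and $r>-1$ if $a$ vanishes somewhere. So each term is integrable. Further, $e^{\ii t}=e^{\ii\theta(z)}e^{\ii\epsilon s}$.

On $s\leq1$ the real and imaginary parts of $e^{\ii\epsilon s}$ are subanalytic. By Theorem \ref{thm:int}(a), this part of the band has an elementary contribution.

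For the part $s>1$ we replace $a$ by $\max(a,1)$, adding $(a/\max(a,1))^{1/q}$ to the components of $c$. Thus we may suppose $a\geq1$. After multiplying $V$ by a cutoff function, we may also suppose that $V$ is $C^\infty$ with compact support on the whole Euclidean space. We must treat
\[
\int_a^b s^r(\log s)^l\,V\bigl(c,(a/s)^{1/q},(s/b)^{1/q}\bigr)e^{\ii\epsilon s}\,ds=\int_a^\infty-\int_b^\infty ,
\]
where the last integral is absent if $b\equiv\infty$. Both integrals converge absolutely. Put $\tau=(a/b)^{1/q}\in[0,1]$, and substitute $s=av$ in the first integral and $s=bv$ in the second. Each becomes a finite sum of terms consisting of a function in $\cC(Z')$, a factor $e^{\ii\epsilon a}$ or $e^{\ii\epsilon b}$, and an integral
\begin{equation}\label{eq:G}
\int_1^\infty K(c,\tau,v)\,e^{\ii\epsilon(v-1)/\eta}\,dv .
\end{equation}
Here $\eta\in(0,1]$ is $1/a$ or $1/b$, and correspondingly $K$ is
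\[
v^r(\log v)^jV(c,v^{-1/q},\tau v^{1/q})\quad\text{or}\quad v^r(\log v)^jV(c,\tau v^{-1/q},v^{1/q}).
\]
The operator $v\partial_v$ acts on $V$ through a linear vector field in its last two arguments, and this preserves $C^\infty_c$. Hence, for $v\geq1$ and $0\leq\tau\leq1$,
\[
|\partial_{c,\tau}^\alpha\partial_v^kK|\leq C_{\alpha,k}\,v^{r+1+|\alpha|-k}.
\]
Integrating by parts $M$ times, we find that \eqref{eq:G} equals
\begin{equation}\label{eq:parts}
\sum_{k<M}(\ii\epsilon\eta)^{k+1}\partial_v^kK(c,\tau,1)+(\ii\epsilon\eta)^M\int_1^\infty\partial_v^MK\cdot e^{\ii\epsilon(v-1)/\eta}\,dv .
\end{equation}
There are no boundary terms at infinity, because either $K$ has compact support in $v$ or $r<-1$.

For $M>r+2$, the expression \eqref{eq:parts} is defined for all $c$, all $\tau\in[0,1]$ and all $\eta\in(0,1]$. One more integration by parts shows that it is independent of $M$. Call it $G(c,\tau,\eta)$. If $M>\max(r+k+2,2k)$, the derivatives of order $k$ of the last term of \eqref{eq:parts} are $O(\eta^{M-2k})$. So all derivatives of $G$ are bounded, and $G$ extends smoothly to $\eta=0$. As $(c,\tau,\eta)$ is a bounded subanalytic map of $z$, the proposition follows.
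\end{proof}

Since $|\log t|\leq t+1/t$, it follows that each function in $\Ce(Z)$ is bounded in absolute value by a subanalytic function. This gives the positive case of Theorem \ref{thm:loci}.

\begin{lemma}\label{lem:pos}
If $g\in\Ce(X\times\R^n)$ is real and nonnegative, then $\Int^1(g)$ is a zero locus.
\end{lemma}

\begin{proof}
Choose a subanalytic function $H\geq 2+|y|^2+g$. Put
\[
J(x,R)=\frac1R\int_{R\leq H(x,y)\leq2R}g(x,y)\,dy
\]
for $R\geq1$, and $J(x,R)=0$ for $R<1$. The integrand is bounded and has bounded support, so $J\in\Ce(X\times\R)$. By Tonelli's theorem, $\int J\,dR=\log2\cdot\int g\,dy$. Now apply Theorem \ref{thm:int}(c).
\end{proof}

\section{Oscillatory sums on a cube}\label{sec:cube}

In this section $u$ runs over $(0,1]^n$, and $\cS$ is the ring of complex $C^\infty$ functions on $[0,1]^n$. We write $u^{-N}$ for $(u_1\cdots u_n)^{-N}$, and $(\log u)^s$ for $\prod(\log u_i)^{s_i}$.

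\begin{definition}
An \emph{amplitude} is a finite sum $a=u^{-N}\sum_s(\log u)^sg_s$ with $s\in\N^n$ and $g_s\in\cS$. Its \emph{expansion} $\hat a$ is obtained by replacing each $g_s$ by its Taylor series at the origin.

A \emph{good sum} is a finite sum $F=\sum_je^{\ii\varphi_j}a_j$, with amplitudes $a_j$ and real functions $\varphi_j\in u^{-N}\cS$, such that each difference $\varphi_j-\varphi_k$ either lies in $\cS$ or has the form $u^{-\mu}U$, with $\mu\in\N^n\setminus\{0\}$ and $U\in\cS$ nowhere zero. The sum is \emph{reduced} if the second case holds whenever $j\neq k$.

A \emph{gauge} is a function $w(t)=t^\omega(1+|\log t|)^b$ on $(0,1]$, with $\omega\in\R$ and $b\in\N$.
\end{definition}

Each good sum can be made reduced by collecting the terms whose phases differ by an element of $\cS$. In one variable we order the monomials $t^k(\log t)^s$ by their size as $t\to0$.

\begin{lemma}\label{lem:one}
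Let $F$ be a reduced good sum in one variable $t$. If all $\hat a_j$ vanish, then $F=O(t^N)$ for all $N$. Otherwise, let $t^k(\log t)^s$ be the largest monomial occurring in some $\hat a_j$. Then, as $t\to0$, one has $F=O(t^k|\log t|^s)$ and
\[
\int_t^{2t}|F(v)|^p\,\frac{dv}v\asymp\bigl(t^k|\log t|^s\bigr)^p\qquad\text{for each }p\in(0,\infty).
\]
In particular, for a gauge $w$, one has $F=O(w)$ if and only if each monomial occurring in some $\hat a_j$ is $O(w)$.
\end{lemma}

\begin{proof}
The first assertion and the upper bounds follow from Taylor's formula. If $\psi=t^{-\mu}U$ with $\mu\geq1$ and $U(0)\neq0$, then near $0$ the function $1/(t\psi')$ is $t^\mu$ times a smooth function. Integration by parts gives, for fixed $C>1$ and $l\in\N$,
\begin{equation}\label{eq:osc}
\int_t^{Ct}e^{\ii\psi(v)}(\log v)^l\,\frac{dv}v=O(t^\mu|\log t|^l).
\end{equation}
Write $F=t^k(\log t)^sS(t)$. Then $S=\sum c_je^{\ii\varphi_j}+o(1)$, with constants $c_j$ not all zero. By \eqref{eq:osc},
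\[
\int_t^{2t}|S|^2\,\frac{dv}{v}\longrightarrow\log2\cdot\sum|c_j|^2 .
\]
Since $S$ is bounded, $|S|$ exceeds a fixed positive constant on a subset of $[t,2t]$ whose measure for $dv/v$ is bounded below. This gives the lower bound.
\end{proof}

We call $k$ the \emph{order} of $F$, and we let the order be $\infty$ if all $\hat a_j$ vanish.

Now let $n$ be arbitrary. A \emph{$u_i$-line} is obtained by fixing the variables other than $u_i$ in $(0,1]$. The restriction of a good sum $F$ to a $u_i$-line is a good sum. We reduce it by collecting the terms whose phase differences have no pole along $u_i=0$. This grouping is the same for all $u_i$-lines, and the coefficients of the resulting expansions depend continuously on the line. Therefore
\begin{equation}\label{eq:open}
\text{the set of $u_i$-lines on which a given monomial occurs is open.}
\end{equation}
Let $\nu_i(F)\in\Z\cup\{\infty\}$ be the least order of $F$ on a $u_i$-line.

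The collected terms may well cancel on every $u_i$-line. The next lemma says that such cancellation is invisible in the expansions at the corner.

\begin{lemma}\label{lem:formal}
Let $F=\sum e^{\ii\varphi_j}a_j$ be a reduced good sum and $w$ a gauge. Suppose that $F=O(w(u_1))$ on each $u_1$-line, with a constant that may depend on the line. Then each monomial $u^\alpha(\log u)^s$ occurring in some $\hat a_j$ satisfies $u_1^{\alpha_1}(\log u_1)^{s_1}=O(w(u_1))$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:one} we may suppose $n\geq2$. Write $u=(u_1,u')$. Expand $a_j$ in $u_1$, and let $a_{j,k,s}(u')$ be the coefficient of $u_1^k(\log u_1)^s$. This is an amplitude in $u'$, and its expansion is the corresponding coefficient of $\hat a_j$.

Suppose the conclusion fails. Let $u_1^k(\log u_1)^s$ be the largest monomial for which some $\hat a_{j,k,s}$ is nonzero, say for $j=j_0$. This monomial is not $O(w)$.

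The part of lowest total degree of $\hat a_{j_0,k,s}$ is a nonzero polynomial in the $u_i^{\pm1}$ and $\log u_i$, $i\geq2$. Hence it is nonzero at some point $u^0\in(0,1]^{n-1}$. From now on put $u'=tu^0$ with $0<t\leq1$. As an amplitude in $t$, the function $a_{j_0,k,s}$ has nonzero expansion, whereas $a_{j,k',s}$ has zero expansion for all $j$ and all $k'<k$.

Let $\Gamma$ be the set of $j$ for which $\psi_j=\varphi_j-\varphi_{j_0}$ has no pole along $u_1=0$. For fixed $t$, the function $\sum_{j\in\Gamma}e^{\ii\psi_j}a_j$ is one of the amplitudes of the reduced form of $F$ on the corresponding $u_1$-line. By Lemma \ref{lem:one}, its coefficient of $u_1^k(\log u_1)^s$ is zero.

For $j\in\Gamma$, the Taylor series of $e^{\ii\psi_j}$ in $u_1$ has the form
\[
e^{\ii\psi_j(0,t)}\Bigl(1+\sum_{l\geq1}b_{j,l}(t)u_1^l\Bigr),
\]
where the $b_{j,l}$ are amplitudes in $t$. Thus, for all $t$,
\begin{equation}\label{eq:coef}
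\sum_{j\in\Gamma}e^{\ii\psi_j(0,t)}\Bigl(a_{j,k,s}(t)+\sum_{l\geq1}b_{j,l}(t)\,a_{j,k-l,s}(t)\Bigr)=0,
\end{equation}
the inner sum being finite.

For distinct $j,j'\in\Gamma$ we have $\psi_j-\psi_{j'}=u^{-\mu}U$ with $\mu_1=0$ and $\mu\neq0$. At $u_1=0$ this is $t^{-|\mu|}$ times a nowhere zero smooth function of $t\in[0,1]$. So the left hand side of \eqref{eq:coef} is a reduced good sum in $t$. Its amplitude of index $j_0$ has the same expansion as $a_{j_0,k,s}$, which is nonzero. By Lemma \ref{lem:one} the sum cannot vanish identically, a contradiction.
\end{proof}

The following proposition is the main step of the paper.

\begin{proposition}\label{prop:corner}
Let $F$ be a good sum and let $w_1,\ldots,w_n$ be gauges. Suppose that, for each $i$, one has $F=O(w_i(u_i))$ on each $u_i$-line, with a constant that may depend on the line. Then there is a constant $C$ such that
\[
|F(u)|\leq C\,w_1(u_1)\cdots w_n(u_n)\qquad\text{on }(0,1]^n .
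\]
\end{proposition}

\begin{proof}
For $J\subset\{1,\ldots,n\}$, let $\cS_J$ consist of the $g\in\cS$ which vanish with all their derivatives on the faces $u_l=0$, $l\in J$. We prove the proposition for good sums whose amplitudes have coefficients $g_s$ in $\cS_J$, by descending induction on $|J|$. The case $J=\emptyset$ is what we want. If $J=\{1,\ldots,n\}$, then $F=O((u_1\cdots u_n)^N)$ for all $N$, and we are done. So let the complement $I$ of $J$ be nonempty, and write $u=(u_I,u_J)$.

The space $\cS_J$ is stable under multiplication by $u_l^{-1}$ and $\log u_l$ for $l\in J$. It is also stable under multiplication by $e^{\ii\psi}$, if $\psi$ is a phase difference without poles along $u_i=0$ for $i\in I$. After collecting terms, we may therefore suppose that
\[
F=\sum_je^{\ii\varphi_j}\,u_I^{-N}\sum_{s\in\N^I}(\log u_I)^s\,g_{j,s},\qquad g_{j,s}\in\cS_J,
\]
and that for fixed $u_J$ this is a reduced good sum in $u_I$.

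For $i\in I$, let $\beta_i(s)$ be the least $\beta\in\N$ with $t^{\beta-N}(\log t)^{s_i}=O(w_i(t))$. Apply Lemma \ref{lem:formal} for each $u_J$ and each $i\in I$. It shows that the Taylor series of $g_{j,s}$ in $u_I$ at $u_I=0$ is divisible by $u_I^{\beta(s)}$.

Let $T_{i,s}$ be the operator which takes the Taylor polynomial of degree $<\beta_i(s)$ in $u_i$ at $u_i=0$. Put
\[
g'_{j,s}=\prod_{i\in I}(1-T_{i,s})\,g_{j,s},\qquad g''_{j,s}=g_{j,s}-g'_{j,s}.
\]
By Taylor's formula with integral remainder, $g'_{j,s}\in u_I^{\beta(s)}\cS_J$. By the divisibility above, $g_{j,s}$ and $g'_{j,s}$ have the same Taylor series along $u_I=0$. So $g''_{j,s}$ lies in $\cS_J$ and vanishes with all its derivatives on $u_I=0$.

Write correspondingly $F=F'+F''$. Each term of $F'$ is $O(w_1(u_1)\cdots w_n(u_n))$ on the whole cube. Hence $F''$ satisfies the hypothesis of the proposition, and it remains to bound $F''$.

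Choose nonnegative smooth functions $\chi_i$, $i\in I$, on $[0,\infty)^I\setminus\{0\}$, homogeneous of degree zero, such that $\sum\chi_i=1$ and $\chi_i$ vanishes where $u_i<\frac12\max_{l\in I}u_l$. The derivatives of $\chi_i(u_I)$ are bounded by negative powers of $|u_I|$, while those of $g''_{j,s}$ are $O(|u_I|^M)$ for all $M$. So $\chi_ig''_{j,s}$ lies in $\cS_J$ and vanishes to infinite order on $u_I=0$. It also vanishes near the other points of the face $u_i=0$. Therefore $\chi_ig''_{j,s}\in\cS_{J\cup\{i\}}$.

Since $|\chi_iF''|\leq|F''|$, the good sum $\chi_iF''$ satisfies the hypothesis of the proposition. By induction it satisfies the conclusion. Summing over $i\in I$ finishes the proof.
\end{proof}

\begin{cor}\label{cor:crit}
Let $F$ be a good sum, $\beta\in\R^n$ and $0<p<\infty$. Then
\[
\int_{(0,1]^n}|F|^p\,u^\beta\,\frac{du}{u_1\cdots u_n}<\infty
\]
if and only if $p\,\nu_i(F)+\beta_i>0$ for all $i$.
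\end{cor}

\begin{proof}
If the inequalities hold, choose $\omega_i$ with $-\beta_i/p<\omega_i<\nu_i(F)$ and apply Proposition \ref{prop:corner} with $w_i=t^{\omega_i}$. Suppose that the $i$-th inequality fails. By \eqref{eq:open}, $F$ has order $\nu_i(F)$ on a nonempty open set of $u_i$-lines. On each of them the integral in $u_i$ diverges, by Lemma \ref{lem:one}. Now use Tonelli's theorem.
\end{proof}

\section{Rectilinearization in families}\label{sec:fam}

Fix $f\in\Ce(X\times\R^n)$. Theorems \ref{thm:loci} and \ref{thm:classes} are invariant under subanalytic bijections of $X$, and they can be proved on each part of a finite subanalytic partition of $X$. By cell decomposition and induction on $\dim X$, we may suppose that $X$ is a bounded open subset of $\R^m$, $m\geq0$, and we may remove from $X$ subanalytic sets of dimension $<m$. Put $d=m+n$ and $\rho(y)=1+|y|^2$.

Write $f$ as a sum of terms \eqref{eq:elem}. Partition $X\times\R^n$ so that, on each part, each difference of two phases has absolute value everywhere $\leq1$ or everywhere $>1$. On each part, apply Theorem \ref{thm:rect} to the following functions: the coordinates of $x$, the function $\rho$, the phases and their differences, the components of the maps $c$, and the subanalytic functions from which the factors $g$ are built. We obtain finitely many \emph{charts}
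\[
\sigma=(\xi,\eta):(0,1)^d\to X\times\R^n .
\]
A normal function has nonnegative exponents if it is bounded, and nonpositive exponents if it is bounded away from zero. It follows that, for each chart, $\xi$ extends analytically to a neighbourhood of $[0,1]^d$ and $F=f\circ\sigma$ is the restriction of a good sum in $d$ variables. Moreover,
\begin{equation}\label{eq:data}
\rho\circ\eta\asymp z^{-\mu},\qquad|\det D\sigma|\asymp\frac{z^\kappa}{z_1\cdots z_d},
\end{equation}
with $\mu\in\N^d$ and $\kappa\in\Z^d$. These data depend on $\sigma$, which we omit from the notation. As $\sigma$ is subanalytic and a local diffeomorphism, its fibers are finite and of bounded cardinality.

We remove from $X$ the points $x$ for which the charts do not cover $\{x\}\times\R^n$ up to a null set. For each chart and each relatively open face of $[0,1]^d$, including the interior, we also remove the critical values of the restriction of $\xi$ to that face. By dimension theory and Sard's theorem, these subanalytic sets have dimension $<m$.

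Fix a chart and $x\in X$. Then $M_x=\xi^{-1}(x)\cap[0,1]^d$ is a compact manifold with corners of dimension $n$, possibly empty. Indeed, at a point $z^0\in M_x$, the functions $z_i$ with $z_i^0\in\{0,1\}$ are part of a local coordinate system on $\xi^{-1}(x)$. Hence $M_x$ is covered by finitely many smoothly embedded copies of $[0,1]^n$, which we call \emph{boxes}, with the following property. On a box with coordinates $u$, each $z_i$ is either nowhere zero or a positive multiple of some $u_l$, and different $i$ give different $l$. The boxes need not be chosen uniformly in $x$.

The restriction of $F$ to a box is a good sum. If $u_l$ is not a multiple of any $z_i$, then $F$ is bounded on each $u_l$-line. For $i=1,\ldots,d$, let $\nu_i(x)$ be the minimum of $\nu_l(F)$ over the boxes on which $z_i$ is a multiple of some $u_l$. Put $\nu_i(x)=\infty$ if there is no such box. Since the amplitudes of $F$ have poles of bounded order, there is an integer $N$ such that
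\begin{equation}\label{eq:lower}
\nu_i(x)\geq-N\qquad\text{for all charts, all $i$ and all $x\in X$.}
\end{equation}

Let $\lambda_x=|dz/d\xi|$ be the Gelfand--Leray density on $M_x$. It is smooth and positive up to the boundary, because $\xi$ is a submersion at each point of $M_x$. On the interior of $M_x$ we have
\begin{equation}\label{eq:GL}
|\eta^*dy|=|\det D\sigma|\,\lambda_x .
\end{equation}
Applying Corollary \ref{cor:crit} on each box, we find for $\beta\in\R^d$ and $0<p<\infty$ that
\begin{equation}\label{eq:crit}
\int_{M_x}|F|^p\,z^\beta\,\frac{\lambda_x}{z_1\cdots z_d}<\infty\quad\Longleftrightarrow\quad p\,\nu_i(x)+\beta_i>0\ \text{ for all }i.
\end{equation}

\begin{proposition}\label{prop:orders}
\leavevmode
\begin{itemize}
\item[(i)] For $0<p<\infty$, one has $x\in\Int^p(f)$ if and only if $p\,\nu_i(x)+\kappa_i>0$ for all charts and all $i$.
\item[(ii)] For each chart and each $k\in\Z^d$, the set of $x\in X$ with $\nu_i(x)\geq k_i$ for all $i$ is a zero locus.
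\end{itemize}
\end{proposition}

\begin{proof}
The charts cover almost all of $\{x\}\times\R^n$, with bounded multiplicity. So (i) follows from \eqref{eq:data}, \eqref{eq:GL} and \eqref{eq:crit}.

For (ii), put $\beta_i=1-2k_i$. Since $\nu_i(x)$ is an integer or $\infty$, the condition $\nu_i(x)\geq k_i$ is equivalent to $2\nu_i(x)+\beta_i>0$. The function
\[
W(x,y)=\sum_{z\in\sigma^{-1}(x,y)}\frac{z^\beta}{z_1\cdots z_d\,|\det D\sigma(z)|}
\]
is subanalytic and nonnegative. By \eqref{eq:GL}, the integral in \eqref{eq:crit} with $p=2$ equals $\int|f(x,y)|^2W(x,y)\,dy$. So our set is $\Int^1(|f|^2W)$, and Lemma \ref{lem:pos} applies.
\end{proof}

\section{Loci of integrability and of boundedness}

We keep the notation of section \ref{sec:fam}.

\begin{proof}[Proof of Theorem \ref{thm:classes}]
By Proposition \ref{prop:orders}(i), the set $\Lambda(x)$ is defined in $(0,\infty)$ by finitely many strict linear inequalities with integer coefficients. This proves the first assertion. If $\nu_i(x)>|\kappa_i|/p_0$, then the corresponding inequality holds for all $p\geq p_0$. By \eqref{eq:lower}, only finitely many other values of $\nu_i(x)$ are possible. This proves the second assertion.
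\end{proof}

For $p=\infty$ we must also detect logarithmic growth. This is done with the following lemma.

\begin{lemma}\label{lem:log}
Let $B\in\Ce(X\times(0,1))$. There is a zero locus $Y\subset X$ with the following property. Suppose that $B(x,\cdot)$ is real, nonnegative, nonincreasing, and bounded by a power of $|\log t|$ as $t\to0$. Then $x\in Y$ if and only if $B(x,t)=O(|\log t|)$ as $t\to0$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:int}(b), there is a function $\tilde B$ of class $\Ce$ on $X\times(0,\frac12)$ which equals $\int_t^{2t}B(x,v)\,dv/v$ whenever this integral converges. For $0<t<\frac18$ put
\[
\Delta(x,t)=\tilde B(x,t)-2\tilde B(x,2t)+\tilde B(x,4t).
\]
Let $Y$ be the set of $x$ for which $\Delta(x,t)/t$ is integrable on $(0,\frac18)$. It is a zero locus by Theorem \ref{thm:int}(c).

Let $x$ be as in the statement. By Proposition \ref{prop:elem} and the Puiseux expansions of subanalytic germs, $B(x,\delta t^q)$ is a good sum in $t$, for suitable $\delta>0$ and $q\geq1$. We may take it reduced and include $0$ among its phases. By Lemma \ref{lem:one} and the growth assumption, no negative powers of $t$ occur in the expansions. By \eqref{eq:osc}, the terms with nonzero phase are small after averaging. So there are a polynomial $Q$ and $\varepsilon>0$ with
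\[
\tilde B(x,t)=Q(\log t)+O(t^\varepsilon).
\]
Hence $x\in Y$ if and only if the second difference of $Q$ vanishes, that is, if and only if $\deg Q\leq1$. By monotonicity,
\[
\log2\cdot B(x,2t)\leq\tilde B(x,t)\leq\log2\cdot B(x,t).
\]
So $\deg Q\leq1$ if and only if $B(x,t)=O(|\log t|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loci}]
\textbf{Case 1: $L^p$ with $p<\infty$.} For each chart, let $k_i$ be the least integer with $pk_i+\kappa_i>0$. By Proposition \ref{prop:orders}(i), the set $\Int^p(f)$ is defined by the conditions $\nu_i(x)\geq k_i$ for all charts and all $i$. By Proposition \ref{prop:orders}(ii), it is a zero locus.

\textbf{Case 2: $L^\infty$.} Good sums are continuous, and $\eta$ is a local diffeomorphism on the interior of $M_x$. So $x\in\Int^\infty(f)$ if and only if $F$ is bounded on the interior of $M_x$ for each chart. By Lemma \ref{lem:one}, this implies that $x$ lies in the set $X_0$ where all $\nu_i(x)$ are $\geq0$. This set is a zero locus by Proposition \ref{prop:orders}(ii).

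Let $x\in X_0$. Proposition \ref{prop:corner} gives $|F|\leq C\prod_i(1+|\log z_i|)^b$ on $M_x$, for some $b$. Hence, for each chart and each $i$, the integral
\[
B_i(x,t)=\int_{M_x\cap\{z_i\geq t\}}|F|^2\,\frac{\lambda_x}{z_i}
\]
is finite, nonincreasing in $t$, and bounded by a power of $|\log t|$ as $t\to0$. As in the proof of Proposition \ref{prop:orders}, it is the integral of $|f|^2$ against a subanalytic weight depending on $(x,t,y)$. So it agrees, for $x\in X_0$, with a function in $\Ce(X\times(0,1))$.

If $F$ is bounded on $M_x$, then $B_i(x,t)=O(|\log t|)$ for all $i$. Suppose that $F$ is unbounded on $M_x$. Apply Proposition \ref{prop:corner} with all gauges equal to $1$. It gives a box and a $u_l$-line on which $F$ is unbounded. Then $u_l$ is a multiple of some $z_i$. Since $x\in X_0$, a monomial $(\log u_l)^s$ with $s\geq1$ occurs on this line, and by \eqref{eq:open} it occurs on an open set of lines. On each of these lines, Lemma \ref{lem:one} shows that $\int_t^1|F|^2\,du_l/u_l$ grows at least like $|\log t|^3$. By Fatou's lemma, $B_i(x,t)/|\log t|\to\infty$.

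Thus $\Int^\infty(f)$ is the set of $x\in X_0$ such that $B_i(x,t)=O(|\log t|)$ for all charts and all $i$. By Lemma \ref{lem:log}, it is a zero locus.

\textbf{Case 3: $L^p_{\rm loc}$.} Choose an integer $L>N$. If $p<\infty$, we also require that $p(L-N)+\kappa_i>0$ for all charts and all $i$. We claim that $f(x,\cdot)\in L^p_{\rm loc}$ if and only if $\rho^{-L}f(x,\cdot)\in L^p$. The theorem then follows from the previous cases, applied to $\rho^{-L}f$.

The implication from right to left is clear. Suppose that $\rho^{-L}f(x,\cdot)\notin L^p$. In the given charts, $\rho^{-L}f$ has orders $\nu_i(x)+L\mu_i$, and these are at least $L-N$ when $\mu_i>0$. We use the proof of Corollary \ref{cor:crit} if $p<\infty$, and Proposition \ref{prop:corner} together with \eqref{eq:open} if $p=\infty$. In both cases we find a box, a coordinate $u_l$ proportional to some $z_i$ with $\mu_i=0$, and a nonempty open set of $u_l$-lines on each of which the $L^p$ condition fails.

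Take a compact set of these lines with nonempty interior. On their union the coordinates other than $u_l$ are bounded away from zero. Since $\mu_i=0$, the function $\rho\circ\eta$ is bounded there. So $f(x,\cdot)$ fails to be $L^p$ on a bounded subset of $\R^n$. This proves the claim.
\end{proof}

\section{Decay rates of oscillatory integrals}

\begin{proof}[Proof of Corollary \ref{cor:fourier}]
The function $E$ is bounded and continuous, and it lies in $\Ce(\R^n)$ by Theorem \ref{thm:int}(b). A bounded function in $L^p$ lies in $L^{p'}$ for all $p'>p$. So (i) follows from Theorem \ref{thm:classes}.

For (ii) we use section \ref{sec:fam} with $X$ a point. Then $d=n$, and for each chart we can take the cube $[0,1]^n$ itself as the only box. Since $E$ is bounded, all $\nu_i$ are $\geq0$. Let $a$ be the minimum of $2\nu_i/\mu_i$ over all charts and all $i$ with $\mu_i>0$.

Suppose that $a<\infty$, and let $b_0$ bound the exponents of the logarithms in all amplitudes. Apply Proposition \ref{prop:corner} with
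\[
w_i=1\ \text{ if }\mu_i=0,\qquad w_i=t^{a\mu_i/2}(1+|\log t|)^{b_0}\ \text{ if }\mu_i>0 .
\]
If $\mu_i>0$, then $z_i^{-1}=O(\rho\circ\eta)$. By \eqref{eq:data} we obtain
\[
|E|\leq C\rho^{-a/2}(1+\log\rho)^{nb_0}
\]
on the image of each chart, and hence everywhere by continuity.

Now take a chart and an index $i$ for which the minimum $a$ is attained. By \eqref{eq:open}, there is a $z_i$-line in the open cube on which the order is $\nu_i$. Along this line $|y|\asymp z_i^{-\mu_i/2}$ as $z_i\to0$. By Lemma \ref{lem:one}, $|y|^a|E(y)|$ does not tend to zero along it.

If $a=\infty$, the upper bound above holds with any finite number in place of $a$. So $E$ decays faster than every power of $|y|$.
\end{proof}

In particular, if $E$ tends to zero at infinity, then $a>0$.

\section*{Some remarks}

The number $p_0$ in Theorem \ref{thm:classes} cannot be omitted. Put $f(x,y)=0$ for $y\leq2$, and
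\[
f(x,y)=\int_0^{2\pi}\frac{y\,e^{\ii xt}}{y-e^{-\ii t}}\,dt=\sum_{k\geq0}y^{-k}\int_0^{2\pi}e^{\ii(x-k)t}\,dt\qquad\text{for }y>2 .
\]
This function lies in $\Ce(\R\times\R)$. For each integer $k\geq1$ we have $f(k,y)=2\pi y^{-k}$ on $y>2$. Hence $\Lambda(k)=(1/k,\infty)$, and infinitely many intervals occur.

The proof of Corollary \ref{cor:fourier} expresses $p_0$ and $a$ through the numerical data $\nu_i,\mu_i,\kappa_i$ of a rectilinearization. We do not compute these data in terms of the map $P$.

\end{document}
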